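\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\usepackage[margin=1.4in]{geometry}
\usepackage{times}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\conv}{conv}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Radon numbers and one-sided approximants}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A one-sided $\varepsilon$-approximant of a finite point set is a multiset which is at least as dense as the given set in every convex set, up to an additive error $\varepsilon$. Bukh and Nivasch proved that in $\mathbb{R}^d$ there are such approximants of bounded size. We show that the same is true in a convexity space if and only if its Radon number is bounded. Moreover, size $\varepsilon^{-h}$ suffices up to logarithmic factors, where $h$ is the Helly number, and the exponent cannot in general be smaller than $h-1$. As a consequence, $k$-fold transversal numbers approach the fractional transversal number at a rate which does not depend on the size of the family.
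\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Vapnik and Chervonenkis \cite{vc} says that if a set system has bounded VC-dimension, then any finite set of points can be replaced by a sample of bounded size which has nearly the same density in every member of the system. The convex sets in $\mathbb{R}^d$ have unbounded VC-dimension, and for them this fails even if the sample may use new points \cite[Proposition 1]{bn}. A substitute is the {\em weak $\eps$-net theorem} of Alon, B\'ar\'any, F\"uredi, and Kleitman \cite{abfk}, which provides a bounded number of points meeting every convex set that contains an $\eps$-fraction of the given points. See \cite{bbz, bmn, rubin} for bounds on the size of such nets.

A weak net tells us nothing about {\em how many} of its points lie in a given convex set. Bukh and Nivasch \cite{bn} discovered that half of this information can be kept. Given a finite multiset $P$, they call a non-empty finite multiset $Y$ a {\em one-sided $\eps$-approximant} for $P$ if
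\[
\frac{|Y\cap C|}{|Y|}\;\geq\;\frac{|P\cap C|}{|P|}-\eps \qquad\text{for every convex set } C,
\]
where points are counted with multiplicity. They proved that every finite set in $\mathbb{R}^d$ has such an approximant whose size depends only on $\eps$ and $d$. Their bound is a tower of height $d$, and they name the search for a reasonable bound as the main problem left open. The proof depends heavily on the structure of $\mathbb{R}^d$, since it uses a regularity lemma for semialgebraic relations, a Ramsey theorem for order types, and the geometry of cyclic polytopes.

Here we ask which property of convex sets is responsible for the existence of one-sided approximants, and which parameter governs their size. Both questions make sense in the following setting.

\medskip

A {\em convexity space} $(X,\mathcal{C})$ consists of a non-empty set $X$ and a family $\mathcal{C}$ of subsets of $X$, the {\em convex sets}, such that
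\begin{itemize}
\item $\emptyset$ and $X$ are convex, and
\item every intersection of convex sets is convex.
\end{itemize}
The smallest convex set containing $A\subset X$ is denoted by $\conv(A)$. The {\em Radon number} is the least $r$ such that any $r$ points can be split into two parts whose convex hulls meet. The {\em Helly number} is the least $h$ such that a finite family of convex sets has a common point whenever any $h$ or fewer of its members do. Levi \cite{levi} proved that the Helly number is smaller than the Radon number, and it can be much smaller. For background see \cite{survey, vandevel}.

For weak nets the first question has been answered. Bukh \cite{bukh} asked whether a bound on the Radon number is enough. Moran and Yehudayoff \cite{my} showed that it is necessary, and that it is sufficient under a separation axiom (see \cite{ks} for later work on such spaces). Holmsen and Lee \cite{hl} removed the separation axiom. They derived a colorful Helly theorem from the Radon number, then a fractional Helly theorem, and finally obtained weak nets from the work of Alon, Kalai, Matou\v{s}ek, and Meshulam \cite{akmm}. That route finds a point in a small fraction of a family of convex sets, whereas an approximant has to preserve densities almost exactly. We know of no published result on one-sided approximants in general convexity spaces.

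\subsection*{Results}
We prove that the Radon number decides whether one-sided approximants exist, and that the Helly number bounds the exponent in their size.

\begin{theorem}\label{main}
For all integers $r>h\geq 2$ there is a constant $c=c(r)$ such that the following holds for $0<\eps\leq \frac12$. In a convexity space with Radon number at most $r$ and Helly number at most $h$, every finite multiset has a one-sided $\eps$-approximant of size at most
\[
c\,\eps^{-h}\log\tfrac1\eps \quad\text{if } h\geq 3,
\qquad\qquad
c\,\eps^{-2}\log^3\tfrac1\eps \quad\text{if } h=2.
\]
\end{theorem}

{\em Remark.} By Levi's theorem we may always take $h=r-1$. A one-sided $\eps$-approximant meets every convex set containing more than an $\eps$-fraction of $P$, so Theorem \ref{main} strengthens the weak net theorem of \cite{hl}. Conversely, if the Radon number is unbounded, then there are not even weak $\frac14$-nets of bounded size \cite{my}. Thus a convexity space admits one-sided $\eps$-approximants of bounded size for every $\eps>0$ if and only if its Radon number is bounded.

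\medskip

The theorem applies to convex lattice sets in $\mathbb{Z}^d$ \cite{onn}, where the approximant consists of lattice points, and to set systems in $\mathbb{R}^d$ whose intersections have bounded Betti numbers \cite{patakova}. For the standard convexity it gives a polynomial bound in place of the tower from \cite{bn}. The exponent in Theorem \ref{main} is within one of the best possible, although we have not determined the optimal value.

\begin{theorem}\label{lower}
For every $h\geq 2$ there is a convexity space with Helly number at most $h$ and Radon number at most $2h$ in which, for every $0<\eps\leq\frac{1}{4h}$, some finite set has no one-sided $\eps$-approximant of size less than $\frac12\lfloor \frac{1}{4h\eps}\rfloor^{h-1}$.
\end{theorem}

{\em Remark.} Let us describe the proof of Theorem \ref{main}. The key idea of Holmsen and Lee is to list all partitions of a short sequence of points and use the fact that one of them must be a Tverberg partition. We use this idea twice. Through their colorful Helly theorem, it shows that a family with few non-intersecting $h$-tuples has a point in {\em almost all} of its members. In a probabilistic form, it shows that independent random samples of the same set have intersecting convex hulls. Together these facts let us move the points of $P$ to new positions in such a way that, for every $A\subset P$, the points coming from $A$ typically land in the convex hull of a small random sample of $A$. The approximant is a random selection of the moved points.

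\medskip

We also give an application to transversals. For a finite family $F$ of non-empty subsets of $X$, let $\tau_k(F)$ be the least size of a multiset with at least $k$ points in every member of $F$. Let $\tau^*(F)$ be the least total weight of a non-negative, finitely supported function on $X$ giving weight at least $1$ to every member. Then $\tau_k(F)\geq k\tau^*(F)$, and $\tau_k(F)/k$ tends to $\tau^*(F)$. In general the speed of convergence cannot be bounded in terms of $\tau^*(F)$, but for convex sets it can.

\begin{theorem}\label{transversal}
For all integers $r>h\geq 2$ there is a constant $c'=c'(r)$ such that the following holds. Let $F$ be a non-empty finite family of non-empty convex sets in a convexity space with Radon number at most $r$ and Helly number at most $h$, and write $\tau^*=\tau^*(F)$. Then for all $k\geq 1$ and $0<\gamma\leq 1$ we have
\[
\tau_k(F)\leq (1+\gamma)k\tau^*+c'\,(\tau^*/\gamma)^{h}\log^3(2\tau^*/\gamma).
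\]
\end{theorem}

\subsection*{Outline of paper}
The moved points are constructed in section \ref{sec:robust} (Lemma \ref{robust}), and in section \ref{sec:sampling} we sample from them to prove Theorem \ref{main}. Section \ref{sec:lower} contains the proof of Theorem \ref{lower}. In section \ref{sec:transversals} we deduce Theorem \ref{transversal} and apply it to graph colorings.

\subsection*{Notation}
We write $[n]=\{1,\dots,n\}$, and $\one[\cdot]$ is the indicator of a statement. Different copies of a point in a multiset $P$ are treated as different elements, and $\mu$ denotes the uniform probability measure on $P$. A {\em $k$-sample} is a sequence $S$ of $k$ independent $\mu$-random elements of $P$. For $A\subset P$, we write $A\cap S$ for the set of terms of $S$ which belong to $A$.

\section{A robust Helly theorem}\label{sec:robust}

In this section and the next we fix integers $r>h\geq 2$, a convexity space $(X,\mathcal{C})$ with Radon number at most $r$ and Helly number at most $h$, and a non-empty finite multiset $P$ of points of $X$. We need two known results.

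\begin{lemma}[Jamison \cite{jamison}]\label{jamison}
Let $t=r^{\lceil\log_2h\rceil}$. For any points $z_1,\dots,z_t\in X$, not necessarily distinct, there is a partition $[t]=T_1\cup\dots\cup T_h$ such that the $h$ sets $\conv\{z_i : i\in T_j\}$ have a common point.
\end{lemma}

\begin{lemma}[Holmsen and Lee \cite{hl}]\label{colorful}
There is an integer $m=m(r)$ such that if $F_1,\dots,F_m$ are finite families of convex sets, each with empty intersection, then $C_1\cap\dots\cap C_m=\emptyset$ for some choice of $C_i\in F_i$.
\end{lemma}

In \cite{hl} the family $\mathcal{C}$ is assumed to be finite. This is no restriction, because passing to the convexity generated by the members of $F_1,\dots,F_m$ enlarges convex hulls and so does not increase the Radon number. Lemma \ref{colorful} remains true when $m$ is increased, and we assume that $m\geq h$.

\medskip

Call an ordered $h$-tuple of convex sets, with repetitions allowed, {\em empty} if its intersection is empty. Our first lemma is a weighted version of a counting argument of Holmsen \cite[Lemma 3.1]{cliques}.

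\begin{lemma}\label{almost}
Let $\lambda$ be a finitely supported measure on $\mathcal{C}$, and let $p$ be the measure of the set of empty $h$-tuples under the product measure $\lambda^h$. Then there is a point $y\in X$ such that
\[
\lambda\{C : y\notin C\}\leq hm\,p^{1/h}.
\]
\end{lemma}

\begin{proof}
Consider the measures $\sigma$ on the set of empty $h$-tuples whose marginals $\sigma_1,\dots,\sigma_h$ satisfy $\sigma_1+\dots+\sigma_h\leq\lambda$. They form a non-empty compact polytope, so we can choose $\sigma$ with the largest possible total mass $z$. By maximality, no empty $h$-tuple has all its entries in the support of $\lambda-\sum_j\sigma_j$. Since the Helly number is at most $h$, some point $y$ lies in all members of this support. Hence
\[
\lambda\{C : y\notin C\}\leq hz .
\]

It remains to show that $z\leq mp^{1/h}$, and we may assume $z>0$. Draw $m$ empty tuples independently from the distribution $\sigma/z$. By Lemma \ref{colorful} we can always pick one entry from each so that the picked sets have empty intersection, and then some $h$ of the picked sets already have empty intersection. Let $\mathcal{E}$ be the set of empty $h$-tuples. A union bound, over the choice of $h$ of the $m$ tuples and of a position in each, gives
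\[
1\leq \binom{m}{h}z^{-h}\sum_{j_1,\dots,j_h\in[h]}(\sigma_{j_1}\times\dots\times\sigma_{j_h})(\mathcal{E})
\leq \binom{m}{h}z^{-h}p. \qedhere
\]
\end{proof}

The proof of Lemma \ref{colorful} in \cite{hl} devotes one color to each partition that Lemma \ref{jamison} might produce. In the next lemma we guess the partition instead.

\begin{lemma}\label{random}
Let $B\subset P$, and let $S_1,\dots,S_h$ be independent $k$-samples. Then
\[
\mu(B)\cdot\Pr\Big(\textstyle\bigcap_{j=1}^h\conv(B\cap S_j)=\emptyset\Big)\leq \dfrac{t\,h^{t+1}}{k}.
\]
\end{lemma}

\begin{proof}
Let $\beta=\mu(B)>0$ and $\gamma=h^{-t}$. Choose $z_1,\dots,z_t$ independently and uniformly from $B$. There are at most $h^t$ ordered partitions of $[t]$ into $h$ parts, and one of them always satisfies the conclusion of Lemma \ref{jamison}. So some fixed partition $T_1,\dots,T_h$ does so with probability at least $\gamma$. Now take $h$ independent sequences, each consisting of $t$ independent uniform elements of $B$. By looking only at the first $|T_j|$ terms of the $j$th sequence, we see that their convex hulls have a common point with probability at least $\gamma$.

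Let $N_j$ be the number of terms of $S_j$ in $B$. Given $N_1,\dots,N_h$, these terms are independent and uniform in $B$. Cutting them into blocks of length $t$, we get $\min_j\lfloor N_j/t\rfloor$ independent repetitions of the experiment above. Since $\gamma\leq\frac12$ and $(1-\gamma)^{1/t}\leq 1-\gamma/t$, the probability in the lemma is at most
\[
\sum_{j=1}^h\E\,(1-\gamma)^{\lfloor N_j/t\rfloor}
\leq 2\sum_{j=1}^h\E\,(1-\gamma/t)^{N_j}
=2h\,(1-\beta\gamma/t)^k\leq 2h\,e^{-\beta\gamma k/t}.
\]
Multiply by $\beta$ and use $2ue^{-u}\leq 1$ with $u=\beta\gamma k/t$.
\end{proof}

A point $x\in A$ lies in $\conv(A)$, but it may have almost no chance of lying in the convex hull of a random sample of $A$. This happens, for example, when $A$ is in convex position in the plane. We now show that the points can be moved so as to repair this for all subsets $A$ at once.

\begin{lemma}\label{robust}
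There is a constant $c_0=c_0(r)$ such that for every $k\geq 1$ there is a map $\varphi:P\to X$ with
\[
\Pr\big(x\in A\ \text{ and }\ \varphi(x)\notin\conv(A\cap S)\big)\leq c_0k^{-1/h}
\qquad\text{for every } A\subset P.
\]
Here $x$ is a $\mu$-random element of $P$ and $S$ is an independent $k$-sample.
\end{lemma}

\begin{proof}
Denote the probability on the left by $\ell(\varphi,A)$, and put
\[
\eta=hm\,(t\,h^{t+1}/k)^{1/h}.
\]
The family $\mathcal{K}=\{\conv(A) : A\subset P\}$ is finite, and $\ell(\varphi,A)$ depends only on which members of $\mathcal{K}$ contain each point $\varphi(x)$. We may therefore regard $\ell$ as the payoff in a finite zero-sum game.

Suppose first that $A$ is drawn from an arbitrary distribution, independently of $S$. We claim that some $\varphi$ has $\E_A\,\ell(\varphi,A)\leq\eta$. For each fixed $x\in P$ define a measure on $\mathcal{K}$ by
\[
\lambda_x(C)=\Pr\big(x\in A\ \text{ and }\ \conv(A\cap S)=C\big).
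\]
Let $(A_1,S_1),\dots,(A_h,S_h)$ be independent copies of $(A,S)$, and let $B=A_1\cap\dots\cap A_h$. The $\lambda_x^h$-measure of the set of empty tuples is
\[
p_x=\Pr\Big(x\in B\ \text{ and }\ \textstyle\bigcap_{j=1}^h\conv(A_j\cap S_j)=\emptyset\Big).
\]
Note that $\conv(B\cap S_j)\subset\conv(A_j\cap S_j)$, and that $B$ is independent of $S_1,\dots,S_h$. Averaging over $x$ and applying Lemma \ref{random} conditionally on $B$, we get $\E_x\,p_x\leq t\,h^{t+1}/k$. Let $\varphi(x)$ be the point given by Lemma \ref{almost} for $\lambda_x$. By Jensen's inequality,
\[
\E_A\,\ell(\varphi,A)=\E_x\,\lambda_x\{C : \varphi(x)\notin C\}\leq hm\,\E_x\,p_x^{1/h}\leq\eta,
\]
as claimed.

By the minimax theorem there is a random map $\psi:P\to X$, taking finitely many values, such that $\E_\psi\,\ell(\psi,A)\leq\eta$ for every $A\subset P$. We make it deterministic by the usual centerpoint argument. Fix $x\in P$ and consider the sets $C\in\mathcal{K}$ with $\Pr(\psi(x)\notin C)<1/h$. Any $h$ of them have a common point, so there is a point $\varphi(x)$ in all of them. Then
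\[
\one[\varphi(x)\notin C]\leq h\cdot\Pr(\psi(x)\notin C)\qquad\text{for every } C\in\mathcal{K},
\]
and therefore $\ell(\varphi,A)\leq h\eta$ for every $A$. Since $h$, $m$, and $t$ are bounded in terms of $r$, the lemma follows.
\end{proof}

{\em Remark.} Lemma \ref{robust} already yields approximants of polynomial size. For a fixed $k$-sample $S$ there are at most $2^k$ sets of the form $\conv(A\cap S)$, so $O(k/\eps^2)$ random points $\varphi(x)$ estimate all their measures to within $\eps$, in expectation. Averaging over $S$, with $k$ of order $\eps^{-h}$, gives size $O(\eps^{-h-2})$. The next section removes the extra factor $\eps^{-2}$.

\section{A sampling theorem}\label{sec:sampling}

Lemma \ref{robust} gives a rule for predicting whether $x\in A$ from a sample: answer yes if $\varphi(x)\in\conv(A\cap S)$. The rule seldom misses a point of $A$. If it also seldom accepts a point outside $A$, then $A\cap S$ can be described by a short list of mistakes, and the sampling error is small. If it often accepts points outside $A$, then $\conv(A)$ receives more than its share of the moved points, and this surplus pays for the sampling error.

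We carry this out at all scales simultaneously. Three of the ingredients are borrowed. Telescoping over scales is the chaining method \cite{dudley}, and encoding a set by the mistakes of a predictor is familiar from sample compression \cite{fw}. Geometrically weighted layers, in which a surplus in one layer pays for a loss in another, appear in the interval chain construction of Bukh and Nivasch \cite{bn}.

\medskip

Fix an integer $L\geq 1$ and set
\[
M=4^L,\qquad W=2^{L+1}-1,\qquad N=\lceil 48W^2\ln M\rceil .
\]
For every integer $j$ let $w_j=2^j/W$ and $\theta_j=w_j/6$, so that $w_0+\dots+w_L=1$. For $0\leq j\leq L$ let $k_j=4^j$, and let $\varphi_j$ be the map from Lemma \ref{robust} for $k=k_j$. We also set $k_{-1}=0$.

Let $(x,l)$ be a random pair in which $x$ has distribution $\mu$ and, independently, $l\in\{0,\dots,L\}$ takes the value $j$ with probability $w_j$. Let $R=((x_u,l_u))_{u\in[N]}$ consist of $N$ independent copies of this pair. Our approximant will be the multiset
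\[
Y=\{\varphi_{l_u}(x_u) : u\in[N]\}
\]
for a suitable outcome of $R$. For a function $f$ on $P\times\{0,\dots,L\}$ we write
\[
\pi(f)=\E f(x,l)\qquad\text{and}\qquad \pi_R(f)=\frac1N\sum_{u=1}^Nf(x_u,l_u).
\]

For the analysis we use an $M$-sample $S=(s_1,\dots,s_M)$, independent of $R$. Given $S$ and $I\subset[M]$, define $g_{-1}^I=0$ and, for $0\leq j\leq L$,
\begin{align*}
g_j^I(x)&=\one\big[\varphi_j(x)\in\conv\{s_i : i\in I,\ i\leq k_j\}\big],\\
f_j^I(x,l)&=\one[l\geq j]\cdot\big(g_j^I(x)-g_{j-1}^I(x)\big).
\end{align*}
Then $f_j^I$ takes values in $\{-1,0,1\}$, and
\begin{equation}\label{telescope}
\sum_{j=0}^Lf_j^I(x,l)=g_l^I(x).
\end{equation}
An index $i$ with $k_{j-1}<i\leq k_j$ is called a {\em mistake} if $g_{j-1}^I(s_i)\neq\one[i\in I]$. Let $Z_j^I$ be the set of all mistakes in $[k_j]$. For fixed $S$, both $f_j^I$ and $Z_j^I$ depend only on $I\cap[k_j]$.

\begin{lemma}\label{sample}
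There is an outcome of $R$ with the following property. For every way of assigning a set $I=I(S)\subset[M]$ to each outcome of $S$, we have
\[
\E_S\sum_{j=0}^L\big(\pi(f_j^I)-\pi_R(f_j^I)\big)
\leq\E_S\sum_{j=0}^L\Big(\theta_j\,\pi(|f_j^I|)+\frac{|Z_j^I|\ln M+1}{\theta_jN}\Big).
\]
\end{lemma}

\begin{proof}
Fix $S$. The set $Z_j^I$ determines $I\cap[k_j]$. Indeed, once $I\cap[k_{i-1}]$ is known we know $g_{i-1}^I$, and then the mistakes in $[k_i]\setminus[k_{i-1}]$ reveal $I\cap[k_i]$. Consequently
\begin{equation}\label{kraft}
\sum_{I\subset[k_j]}M^{-|Z_j^I|}\leq\sum_{Z\subset[k_j]}M^{-|Z|}=(1+1/M)^{k_j}\leq e.
\end{equation}

Let $f$ take values in $\{-1,0,1\}$ and let $0<\theta\leq1$. Then $e^{-\theta f}\leq 1-\theta f+\theta^2|f|$, and so $\pi(e^{-\theta f})\leq\exp(-\theta\pi(f)+\theta^2\pi(|f|))$. Since the terms of $R$ are independent, it follows that
\begin{equation}\label{moment}
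\E_R\exp\Big(\theta N\big(\pi(f)-\pi_R(f)-\theta\pi(|f|)\big)\Big)\leq 1.
\end{equation}
Define
\[
V_j=\sum_{I\subset[k_j]}M^{-|Z_j^I|}\exp\Big(\theta_jN\big(\pi(f_j^I)-\pi_R(f_j^I)-\theta_j\pi(|f_j^I|)\big)\Big).
\]
By \eqref{kraft} and \eqref{moment} we have $\E_RV_j\leq e$ for every $S$, and hence $\E_R\E_S\ln V_j\leq 1$ by Jensen's inequality. We can therefore fix an outcome of $R$ such that
\begin{equation}\label{choice}
\E_S\sum_{j=0}^L\frac{\ln V_j}{\theta_jN}\leq\sum_{j=0}^L\frac{1}{\theta_jN}.
\end{equation}
Each term in the definition of $V_j$ is at most $V_j$. Taking logarithms, we find that for every $S$ and every $I\subset[M]$,
\[
\pi(f_j^I)-\pi_R(f_j^I)\leq\theta_j\,\pi(|f_j^I|)+\frac{|Z_j^I|\ln M+\ln V_j}{\theta_jN}.
\]
Now sum over $j$, average over $S$, and apply \eqref{choice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $R$ as in Lemma \ref{sample}, and let $Y$ be the corresponding multiset. Let $C$ be a convex set and $A=P\cap C$. We apply the lemma with $I=\{i : s_i\in A\}$, and drop the superscript $I$. For $-1\leq j\leq L$ define
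\[
\delta_j=\Pr\big(g_j(x)\neq\one[x\in A]\big),\qquad
a_j=\Pr\big(x\in A\text{ and }g_j(x)=0\big),
\]
where the probabilities are over $S$ and an independent $\mu$-random $x$. Lemma \ref{robust} gives $a_j\leq c_04^{-j/h}$ for $j\geq 0$. We need no upper bound on $\delta_j$ other than $\delta_{-1}\leq 1$.

If $g_l(x)=1$, then $\varphi_l(x)\in C$. So by \eqref{telescope},
\begin{equation}\label{first}
\frac{|Y\cap C|}{N}\geq\E_S\sum_{j=0}^L\pi_R(f_j).
\end{equation}
Since $\Pr(g_j(x)=1)=\mu(A)-a_j+(\delta_j-a_j)$, the same identity gives
\begin{equation}\label{second}
\E_S\sum_{j=0}^L\pi(f_j)=\mu(A)+\sum_{j=0}^Lw_j\delta_j-2\sum_{j=0}^Lw_ja_j .
\end{equation}

We now estimate the three contributions to the right-hand side in Lemma \ref{sample}. Put $\Delta=\sum_{j=-1}^Lw_j\delta_j$. If $g_j(x)\neq g_{j-1}(x)$, then one of the two values differs from $\one[x\in A]$. Thus $\E_S\,\pi(|f_j|)\leq\delta_j+\delta_{j-1}$, and
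\[
\sum_{j=0}^L\theta_j\,\E_S\,\pi(|f_j|)\leq\sum_{j=-1}^L(\theta_j+\theta_{j+1})\delta_j=\frac{\Delta}{2}.
\]
The function $g_{i-1}$ depends only on the first $k_{i-1}$ terms of $S$. So each index in $[k_i]\setminus[k_{i-1}]$ is a mistake with probability exactly $\delta_{i-1}$, and $\E_S|Z_j|\leq\sum_{i=0}^j4^i\delta_{i-1}$. Using $\sum_{j\geq i}1/\theta_j= 12W/2^i$ and $2^i=2Ww_{i-1}$, we obtain
\[
\sum_{j=0}^L\frac{\E_S|Z_j|\ln M}{\theta_jN}
\leq\frac{12W\ln M}{N}\sum_{i=0}^L2^i\delta_{i-1}
\leq\frac{24W^2\ln M}{N}\,\Delta\leq\frac{\Delta}{2}.
\]
Finally, $\sum_{j=0}^L1/(\theta_jN)\leq 12W/N\leq 1/(2W)$. As $w_{-1}\delta_{-1}\leq 1/(2W)$, the three contributions add up to at most
\[
\Delta+\frac{1}{2W}\leq\sum_{j=0}^Lw_j\delta_j+\frac1W .
\]
When we combine this with \eqref{first} and \eqref{second}, the terms $w_j\delta_j$ cancel, leaving
\[
\frac{|Y\cap C|}{N}\geq\mu(A)-\frac1W\Big(1+2c_0\sum_{j=0}^L2^{j(1-2/h)}\Big).
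\]

It remains to choose $L$. Recall that $W\geq 2^L$ and $N=O(M\log M)$. If $h\geq 3$, then the last sum is at most $5\cdot 2^{L(1-2/h)}$, and the error is at most $(1+10c_0)M^{-1/h}$. We can make this at most $\eps$ with $M=O(\eps^{-h})$. If $h=2$, then the error is at most $(1+2c_0(L+1))2^{-L}$, which can be made at most $\eps$ with $M=O(\eps^{-2}\log^2\frac1\eps)$. All implied constants depend only on $r$, and the theorem follows.
\end{proof}

\section{A lower bound}\label{sec:lower}

Our example is built from the coordinatewise order on a grid. It is close in spirit to the stair-convexity of Bukh, Matou\v{s}ek, and Nivasch \cite{bmn}, and the argument follows the pattern of Schmidt's lower bound for the discrepancy of convex sets \cite{schmidt}.

\begin{proof}[Proof of Theorem \ref{lower}]
Let $d=h-1$ and $X=\{1,2,\dots\}^d$, ordered coordinatewise. The convex sets are the sets $U\cap\{a : a\leq b\}$, where $U\subset X$ is closed upwards and $b\in\{1,2,\dots,\infty\}^d$. This family contains $\emptyset$ and $X$ and is closed under intersections.

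Consider finitely many sets $U_i\cap\{a : a\leq b_i\}$, any $d+1$ of which meet. Let $b$ be the coordinatewise minimum of the $b_i$. It is determined by at most $d$ of them, so each $U_i$ contains a point below $b$. The coordinatewise maximum of these points lies in all the sets. Hence the Helly number is at most $d+1=h$.

Given $2d+2$ points, choose a set $T_1$ of at most $d$ of them which attains the maximum in every coordinate. Choose $T_2$ in the same way among the remaining points. At least two points $u,v$ are left. Their coordinatewise maximum lies in both $\conv(T_1\cup\{u\})$ and $\conv(T_2\cup\{v\})$. Hence the Radon number is at most $2d+2=2h$.

Let $n=\lfloor\frac{1}{4h\eps}\rfloor$ and $P=[n]^d$, and let $Y$ be a one-sided $\eps$-approximant for $P$. Replace any points of $Y$ outside $P$ by arbitrary points of $P$, and let $\nu$ be the uniform distribution on the resulting multiset. Then $\nu(C)\geq\mu(C)-\eps$ for every convex set $C\subset P$. Write $|a|=a_1+\dots+a_d$. The sets $\{a\in P : a_i\leq j\}$ are convex, and summing over $i\in[d]$ and $j\in[n]$ gives
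\[
\E_\nu|a|\leq\E_\mu|a|+dn\eps .
\]

Let $Q$ be the set of points of $P$ outside the support of $\nu$. For $j\in[dn]$, the set
\[
\{a\in P : |a|>j\}\cup\{a\in Q : |a|=j\}
\]
is closed upwards in $P$, and therefore convex. It follows that
\[
\nu(|a|>j)\geq\mu(|a|>j)+\mu(a\in Q,\ |a|=j)-\eps .
\]
Summing over $j$, we get $\E_\nu|a|\geq\E_\mu|a|+\mu(Q)-dn\eps$. Thus $\mu(Q)\leq 2dn\eps\leq\frac12$, and so $|Y|\geq n^d/2$.
\end{proof}

{\em Remark.} For $h=2$ the exponent $h-1$ is not sufficient. Take a generalized quadrangle of order $(q,q)$, which exists for every prime power $q$ \cite{pt}. It has a set $P$ of $n=(q+1)(q^2+1)$ points and equally many lines. Every line has $q+1$ points, every point is on $q+1$ lines, and there are no triangles. Add a new point $y_\ell$ for each line $\ell$. Declare convex the empty set, the whole space, the singletons, and the sets $\{y_\ell\}\cup B$ with $B\subset\ell$.

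Pairwise intersecting lines are concurrent, so the Helly number is $2$. Among any four points, either two have the whole space as their hull, or all four lie in one set $\{y_\ell\}\cup\ell$ and any two of them have $y_\ell$ in their hull. So the Radon number is at most $4$. Now let $\eps=(q+1)/(3n)$. For each line $\ell$, a one-sided $\eps$-approximant $Y$ for $P$ must contain either $y_\ell$ or two thirds of the points of $\ell$. Hence $n\leq|Y|+\frac32|Y|$, which gives $|Y|=\Omega(\eps^{-3/2})$. We do not know the optimal exponent for $h=2$, which lies between $\frac32$ and $2$.

\section{Multiple transversals}\label{sec:transversals}

\begin{proof}[Proof of Theorem \ref{transversal}]
The linear program defining $\tau^*$ has a rational optimal solution. Clearing denominators, we get a finite multiset $P$ such that every member of $F$ contains at least $|P|/\tau^*$ of its points. Apply Theorem \ref{main} with $\eps=\gamma/(2\tau^*)$, and let $Y$ be the resulting approximant. Every member of $F$ contains at least
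\[
\frac{(1-\gamma/2)|Y|}{\tau^*}\geq\frac{|Y|}{(1+\gamma)\tau^*}
\]
points of $Y$. So $\lceil(1+\gamma)k\tau^*/|Y|\rceil$ copies of $Y$ put at least $k$ points in every member, and their total size is at most $(1+\gamma)k\tau^*+|Y|$.
\end{proof}

It is useful that the exponent depends on the Helly number alone. For a graph $G$, let $\chi_k(G)$ be the least number of independent sets, with repetitions allowed, which cover every vertex at least $k$ times. Let $\chi_f(G)$ be the fractional chromatic number. Wagon \cite{wagon} bounded the chromatic number of a graph with no induced matching of size $s$ by a polynomial of degree $2s-2$ in its clique number. In terms of $\chi_f$ we get an exponent which does not depend on $s$.

\begin{theorem}
For every $s\geq 2$ there is a constant $c''=c''(s)$ such that every graph $G$ with no induced matching of size $s$ satisfies
\[
\chi_k(G)\leq(1+\gamma)k\,\chi_f(G)+c''\,(\chi_f(G)/\gamma)^2\log^3(2\chi_f(G)/\gamma)
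\]
for all $k\geq 1$ and $0<\gamma\leq 1$.
\end{theorem}

\begin{proof}
We use the convexity space associated with $G$ in \cite[section 3]{survey}. Its points are the maximal independent sets of $G$. Its convex sets are $\emptyset$ and the sets $C_U=\{\sigma : U\subset\sigma\}$ for $U\subset V(G)$. The family $F=\{C_{\{v\}} : v\in V(G)\}$ has $\tau_k(F)=\chi_k(G)$ and $\tau^*(F)=\chi_f(G)$. Some sets $C_{U_i}$ have a common point exactly when $\bigcup_iU_i$ is independent, so the Helly number is at most $2$.

By Theorem \ref{transversal} it now suffices to bound the Radon number. This is done in \cite{survey}, and we include the short argument. Suppose that $2^s$ points $\sigma_a$, indexed by $a\in\{0,1\}^s$, have no Radon partition. For each $i\in[s]$, split them according to the value of $a_i$. The two hulls are disjoint, so there is an edge $u_iv_i$ with $u_i\in\sigma_a$ whenever $a_i=0$ and $v_i\in\sigma_a$ whenever $a_i=1$. For $i\neq j$, any endpoint of $u_iv_i$ and any endpoint of $u_jv_j$ lie in a common $\sigma_a$, and so they are not adjacent. These $s$ edges therefore form an induced matching, a contradiction. Hence the Radon number is at most $2^s$.
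\end{proof}

{\em Remark.} Our constants inherit the large value of $m(r)$ from Lemma \ref{colorful}, and we have made no attempt to optimize them. The more interesting problem is to close the gap between the exponents $h-1$ and $h$. The argument of section \ref{sec:sampling} uses nothing about the space except Lemma \ref{robust}, so a better rate in that lemma would lower the exponent for every $h\geq 3$.

\end{document}
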